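# A many-body adiabatic theorem in the Gross–Pitaevskii regime

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ bosons in $\mathbb R^3$ in the Gross–Pitaevskii scaling, in a trap that is deformed over a time $T$. We prove an adiabatic theorem for the $N$-body Schrödinger equation, with no relation between $N$ and $T$ and no smallness condition on the interaction. Starting from the ground state, the excess energy is $O(N/T^2)$ and the condensate depletion is $O(N^{-1}+T^{-2})$. In particular, the adiabatic and large-$N$ limits commute. A Gevrey ramp of duration polylogarithmic in $N$ carries the exact $N$-body ground state to the final ground state, up to a vanishing error in norm. This holds even though the state can be asymptotically orthogonal to the instantaneous ground state along the way.

## 1. Introduction

### Setting

For $s\in[0,1]$ let $h_s=-\Delta+U_s$ and
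$$H_s=\sum_{j=1}^N (h_s)_j+\sum_{i<j}N^2V(N(x_i-x_j))\qquad\text{on }L^2_{\rm sym}(\mathbb R^{3N}).$$
We assume:

**(V)** $0\le V\in L^3(\mathbb R^3)$ is radial and compactly supported, with scattering length $\mathfrak a>0$.

**(U)** $U$ is smooth. For some $m>0$ we have $U_s(x)\ge c\langle x\rangle^m$ and $|\partial_s^j\nabla^i U_s(x)|\le C_j\langle x\rangle^m$ for all $j\ge0$ and $0\le i\le4$.

Up to an irrelevant additive constant, this includes time-dependent harmonic traps. The ramp is *flat* if $\partial_s^jU=0$ at $s=0,1$ for all $j\ge1$. It is *$\gamma$-Gevrey*, with $\gamma>1$, if $C_j\le C^{j+1}(j!)^\gamma$.

Let $\Omega_s$ be the ground state of $H_s$ and $E_s$ its energy. Let $\psi_s>0$ be the normalized minimizer [LSY] of the Gross–Pitaevskii (GP) functional
$$\mathcal E_s(u)=\langle u,h_su\rangle+4\pi\mathfrak a\|u\|_4^4,\qquad \mathcal E_s'(u):=h_su+8\pi\mathfrak a|u|^2u .$$
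Put $e_s=\mathcal E_s(\psi_s)$ and define $\mu_s$ by $\mathcal E'_s(\psi_s)=\mu_s\psi_s$. The operator $L_s=h_s+8\pi\mathfrak a\psi_s^2-\mu_s$ is nonnegative, with kernel $\mathbb C\psi_s$. Set $\chi_s=L_s^{-1}\dot\psi_s\perp\psi_s$.

We study normalized finite-energy solutions of
$$i\varepsilon\,\partial_s\Psi(s)=H_s\Psi(s),\qquad \varepsilon=1/T .$$
If $\Gamma(s)$ is the one-particle density matrix, of trace one, the *excess energy* and the *depletion* are
$$X(s)=\langle\Psi(s),(H_s-E_s)\Psi(s)\rangle,\qquad D(s)=1-\langle\psi_s,\Gamma(s)\psi_s\rangle .$$

### Results

All constants are independent of $N\ge2$, $T\ge1$, $s$ and the initial state, unless indicated.

**Theorem 1.** Assume (V) and (U). Then $1-|\langle\Omega_s,\Psi(s)\rangle|^2\le CX(s)$, and the following hold.

(a) For all $s\in[0,1]$,
$$X(s)\le C\Big(X(0)+\frac N{T^2}\Big),\qquad D(s)\le C\Big(\frac{1+X(0)}N+\frac1{T^2}\Big).$$

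(b) If the ramp is flat, then $X(1)\le C_n\big(X(0)+NT^{-n}\big)$ for every $n$.

(c) If the ramp is flat and $\gamma$-Gevrey, there is $c>0$ such that for every $n$,
$$X(1)\le C_n\big(X(0)+T^{-n}+Ne^{-cT^{1/\gamma}}\big).$$

Take $\Psi(0)=\Omega_0$. By (a),
$$\sup_s\operatorname{tr}\big|\Gamma(s)-|\psi_s\rangle\langle\psi_s|\big|\le C(N^{-1/2}+T^{-1}),$$
so the limits $N\to\infty$ and $T\to\infty$ can be taken in either order or jointly. By (c), if $T\ge K(\log N)^\gamma$ with $K$ large, then $\Psi(1)$ equals $\Omega_1$ up to a phase and an error $O(T^{-\infty})$ in norm.

The next theorem shows that the rate in (a) is exact, and that $(\log N)^\gamma$ cannot be replaced by $\log N$.

**Theorem 2.** Assume (V) and (U), and let $\Psi(0)=\Omega_0$.

(a) If $\partial_sU=0$ at $s=0$, then
$$X(s)=\frac N{T^2}\langle\chi_s,L_s\chi_s\rangle+O\Big(\frac N{T^3}+\frac{\sqrt N}T+1\Big),\qquad \sqrt{D(s)}=\frac{\|\chi_s\|}T+O\Big(\frac1{T^2}+\frac1{\sqrt N}\Big).$$
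At each $s$ where $\partial_sU_s$ is not constant in $x$, we have $\chi_s\neq0$ and
$$|\langle\Omega_s,\Psi(s)\rangle|\le C_s\big(T/\sqrt N+1/T\big).$$

(b) Let $U_s(x)=1+|x-(y(s),0,0)|^2$ be a nonconstant flat ramp. For every $K$ there are arbitrarily large $N$, and times $T\ge K\log N$, with $|\langle\Omega_1,\Psi(1)\rangle|^2\le e^{-1/2}$.

Section 9 extends Theorems 1 and 2(a) to shallow, non-confining wells at weak coupling.

### Previous results

*Effective equations.* Gang and Grech [GG] proved an adiabatic theorem for the GP equation with small data in a well with one bound state. They pointed out that derivations of that equation are not uniform in time, and left aside the interchange of the adiabatic and particle-number limits. Other nonlinear adiabatic theorems appear in [Sp, FJ]. Recently Bachmann and Schraven [BaS] proved an $O(1/T)$ theorem for the repulsive GP equation in confining traps, without smallness. None of these results concerns the $N$-body dynamics. The two limits need not commute in general [WL].

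*Many-body GP dynamics.* The GP equation was derived in [ESY, Pi], with the optimal rate in [BrS, BK] and with a norm approximation in [COS]. The available error bounds grow at least exponentially in time, so they reach at most times of order $\log N$.

*Many-body adiabatic theory.* Since $\dot H_s$ is of order $N$, the classical theorems [Ka, ASY, Ne] need $T$ to exceed a power of $N$. Theorems uniform in the system size are known for spin systems and lattice fermions [BDF, MT, HT]. They rest on Lieb–Robinson bounds, which are not available here.

To my knowledge, Theorem 1 is the first adiabatic theorem for an interacting continuum Bose gas that is uniform in the particle number. It does not cover hard cores or the thermodynamic limit at fixed density.

### Method

We complete the square in $H_s$ around an arbitrary condensate $\varphi$, following ideas of [NNRT, Br, BK]. We then pass to a unitary frame that transports both $\varphi$ and its short-range correlations. Its generator is related to operators used in [BrS, BK]. A moving-frame energy argument for the GP equation appears in [BaS].

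The main new estimate, Lemma 6, implies that in this frame *every* derivative of the excitation Hamiltonian is bounded by the excitation energy, uniformly in $N$. The path $\varphi$ need not solve any equation. We use this estimate both to continue the known spectral gap to moving condensates and to run the superadiabatic expansion uniformly in $N$.

## 2. Conventions and quoted results

A family $x_t$ in a Banach space is **regular** if it is smooth in $t$ and each derivative, including the zeroth, is bounded independently of $t$, $N$ and $\varepsilon$. The space may depend on $N$. We write $\langle A\rangle$ for an expectation value, and $\lambda_0(A)\le\lambda_1(A)$ for the first two min–max values of $A$.

We use two static results, each for a *fixed* $s$ and large $N$. Their hypotheses follow from (V) and (U).

**(S1)** [BSS1, Theorem 1.1]. There are $\kappa,C>0$ such that
$$H_s\ge Ne_s+2\kappa\sum_j(1-|\psi_s\rangle\langle\psi_s|)_j-C.$$

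**(S2)** [NT, Theorem 1]; see also [BSS2]. The low-lying eigenvalues of $H_s-E_s$ converge to those of the second quantization of $(L_s^{1/2}(L_s+16\pi\mathfrak a\psi_s^2)L_s^{1/2})^{1/2}$ on $\psi_s^\perp$. We only use the consequence $\liminf_N(\lambda_1(H_s)-\lambda_0(H_s))>0$.

We also use the standard existence theory [Ki]. For a smooth family of closed semibounded forms $A(s)$ with common domain $\mathfrak D$, the equation $i\varepsilon\dot\Phi=A\Phi$ has a unique unitary propagator preserving $\mathfrak D$, and $\frac d{ds}\langle A\rangle=\langle\dot A\rangle$.

Let $f$ solve $-2\Delta f+Vf=0$ with $f(\infty)=1$. Put
$$V_N=N^3V(N\cdot),\qquad \omega=N(1-f(N\cdot)),\qquad v_N=V_N(1-\omega/N).$$
Then $-2\Delta\omega=v_N\geq 0$ and $\int v_N=8\pi\mathfrak a$. By Newton's theorem and $0\le f\le1$,
$$0\le\omega\le\min(N,\mathfrak a/|x|),\qquad|\nabla\omega|\le\mathfrak a/|x|^2,\qquad\|\nabla\omega\|_2^2=\tfrac12\textstyle\int\omega v_N\le CN. \tag{1}$$

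Finally, $\mathcal Q$ denotes the form domain of $h_s$, and $Y=\{u:\langle x\rangle^{m+4}u\in H^4\}$. The space $Y$ is an algebra. Its elements and their first two derivatives are $O(\langle x\rangle^{-m-4})$.

## 3. Slow solutions of the GP equation

For normalized $\varphi$ write $q=1-|\varphi\rangle\langle\varphi|$. A **slow path with defect** $\varrho=\varrho(\varepsilon)$ is a family $\varphi_s$, regular in $Y$, such that:

- $\|\varphi\|=1$ and $\langle\varphi,\dot\varphi\rangle=0$;
- $\varphi_s$ is a scalar multiple of $\psi_s+\varepsilon\xi_s$, with $\xi$ regular in $Y$;
- $\rho:=q(\mathcal E'_s(\varphi)-i\varepsilon\dot\varphi)$ is $\varrho$ times a regular family in $L^2$.

**Lemma 3.** Let $\varepsilon$ be small. The path $\varphi=\psi$ has defect $\varepsilon$. For each $n\ge1$ there is a slow path with defect $\varepsilon^{n+1}$, and for $n=1$ one can take $\xi=i\chi$. For a $\gamma$-Gevrey ramp there is a slow path with defect $e^{-c\varepsilon^{-1/\gamma}}$. If the ramp is flat, then $\xi$ and $\dot\varphi$ vanish to infinite order at $s=0,1$.

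*Proof.* Let $Y_+=\{u\in Y:\Delta u,\ \langle x\rangle^mu\in Y\}$, which embeds compactly in $Y$. Since $|\nabla^iU|\le CU$, standard weighted elliptic estimates show that $h_s:Y_+\to Y$ is an isomorphism and that $\psi_s\in Y_+$. Define $F_s:Y_+\times\mathbb C\to Y\times\mathbb C$ by
$$F_s(u,\mu)=\big(\mathcal E'_s(u)-\mu u,\ \|u\|^2-1+i\operatorname{Im}\langle\psi_s,u\rangle\big).$$
For $z=(\zeta,l)$ write $F_s((\psi_s,\mu_s)+z)=\mathcal L_sz+Q_s(z)$. Here $Q_s$ is a sum of bounded quadratic and cubic maps on $Y\times\mathbb C$, and
$$\mathcal Lz=\big((L+16\pi\mathfrak a\psi^2)\operatorname{Re}\zeta+iL\operatorname{Im}\zeta-l\psi,\ \ 2\langle\psi,\operatorname{Re}\zeta\rangle+i\langle\psi,\operatorname{Im}\zeta\rangle\big).$$
This real-linear map is a compact perturbation of an isomorphism. It is injective because $L+16\pi\mathfrak a\psi^2>0$ and $\ker L=\mathbb C\psi$. Hence it is an isomorphism.

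The implicit function theorem, applied to real $(u,\mu)$, gives a local smooth branch of stationary solutions. Along it, $0$ remains the lowest eigenvalue of $L$. The branch therefore consists of minimizers, by the identity
$$\mathcal E(u)-\mathcal E(\psi)=\langle u,Lu\rangle+4\pi\mathfrak a\big\||u|^2-\psi^2\big\|_2^2\qquad(\|u\|=1). \tag{2}$$
So $\psi_s$, $\mu_s$ and $\mathcal L_s^{-1}$ are smooth in $s$. They are $\gamma$-Gevrey if $U$ is, because the Banach-space implicit function theorem preserves Gevrey classes [HSS].

Starting from $z_0=0$, define
$$R_n=F_s((\psi,\mu)+z_n)-i\varepsilon(\dot\psi+\dot\zeta_n,0),\qquad z_{n+1}=z_n-\mathcal L^{-1}R_n .$$
Then $R_0=-i\varepsilon(\dot\psi,0)$, $z_1=(i\varepsilon\chi,0)$, and
$$R_{n+1}=Q(z_{n+1})-Q(z_n)-i\varepsilon(\dot\zeta_{n+1}-\dot\zeta_n,0). \tag{3}$$
By induction, $z_n/\varepsilon$ and $R_n/\varepsilon^{n+1}$ are regular for each $n$. For a flat ramp they vanish to infinite order at the endpoints.

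In the Gevrey case we truncate optimally, as in [Ne]. The norms $|z|_b=\sum_jb^j(j!)^{-\gamma}\sup_s\|\partial_s^jz\|$ are submultiplicative up to a constant, and they are finite on the coefficients for some $b_0>0$. They satisfy
$$|\dot z|_{b'}\le C(b-b')^{-\gamma}|z|_b\qquad(b_0/2\le b'<b\le b_0).$$
Put $b_n=b_0(1-n/(2n_*))$ and $r_n=|R_n|_{b_n}$ for $n\le n_*$. As long as $\sum_{i\le n}r_i\le2r_0=O(\varepsilon)$, equation (3) gives $r_{n+1}\le C\varepsilon(1+n_*^\gamma)r_n$. Choose $n_*=\lfloor(c/\varepsilon)^{1/\gamma}\rfloor$ with $c$ small. Then $r_{n+1}\le r_n/2$ for all $n<n_*$, so $z_{n_*}/\varepsilon$ and $2^{n_*}R_{n_*}$ are regular.

In either case let $\varphi=e^{i\vartheta}(\psi+\zeta_n)/\|\psi+\zeta_n\|$, with $\vartheta$ chosen so that $\langle\varphi,\dot\varphi\rangle=0$. The second component of $R_n$ controls $\|\psi+\zeta_n\|^2-1$, and $q$ annihilates multiples of $\varphi$. This gives the stated defects. ∎

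## 4. The moving frame

In this section a **path** is a map $t\mapsto(s(t),\varphi_t)$, regular in $[0,1]\times Y$, with $\|\varphi\|=1$ and $\langle\varphi,\dot\varphi\rangle=0$. Constants depend on the path only through its regularity bounds.

### 4.1 Definitions

Put
$$k(x,y)=\tau\,\omega(x-y)\varphi(x)\varphi(y),\qquad k_x=k(x,\cdot),\qquad\sigma=(q\otimes q)\dot k .$$
Here $\tau_t$ is a regular real scalar. It equals $1$ except when we construct a trial state. Let $K$ be the operator with kernel $k$, and let $\mathcal V=L^2(\mathbb R^6,V_N(x-y)\,dx\,dy)$. From (1), the decay of $\varphi$ and the Schur test we obtain:

**(K)** The following are regular: $k$ in $L^2(\mathbb R^6)$ and in $L^\infty_xL^2_y$; $K$ in $\mathcal B(L^2,\mathcal Q)$; $N^{-1/2}k$ in $\mathcal Q\otimes L^2$; and $N^{-1}k$ in $\mathcal V$.

We compute on Fock space with $N$ as a parameter, and estimate on sectors with $N+O(1)$ particles. With the usual annihilation operators, set
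$$\alpha_x=\frac{a_x}{\sqrt N},\qquad\alpha_0=\frac{a(\varphi)}{\sqrt N},\qquad\beta_x=\alpha_x-\varphi(x)\alpha_0,\qquad\nu=1-\alpha_0^*\alpha_0 .$$
Then $[\beta_x,\beta_y^*]=N^{-1}q(x,y)$, and $\alpha_0,\alpha_0^*$ commute with $\beta,\beta^*$. Write $\beta^*(u)=\int u(x)\beta_x^*\,dx$ and $S_A^*=\iint A(x,y)\beta_x^*\beta_y^*$. The number of excitations $\mathcal N=d\Gamma(q)$ equals $N\nu$ on the $N$-particle sector.

Define
$$c_x=\beta_x+\beta^*(k_x)\alpha_0^2,\qquad d_{xy}=\alpha_x\alpha_y-\big(\varphi(x)\varphi(y)-N^{-1}k(x,y)\big)\alpha_0^2,$$
and the nonnegative forms
$$\mathcal K=N\int c_x^*\,h\,c_x\,dx+\frac N2\iint V_N(x-y)\,d_{xy}^*d_{xy}\,dx\,dy,\qquad\mathcal Z=\mathcal K+\mathcal N+1 .$$
With $\Lambda(u)=N(\beta^*(u)\alpha_0+\mathrm{h.c.})$, the excitation Hamiltonian is
$$G=H_s-N\mathcal E_s(\varphi)-\Lambda(\mathcal E_s'(\varphi)). \tag{4}$$
The forms $G$, $\mathcal K$ and $\mathcal N$ do not depend on the phase of $\varphi$. For $\varphi=\psi_s$ we have $G=H_s-Ne_s$.

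The frame is the unitary family defined by $\dot W=BW$ and $W(0)=1$, where
$$B=N\big(\beta^*(\dot\varphi)\alpha_0-\tfrac12S_\sigma^*\alpha_0^2\big)-\mathrm{h.c.}$$
This generator is the second quantization of finite-rank one- and two-body operators whose ranges lie in the form domain. So, for fixed $N$, the map $W$ is smooth as a family of bounded operators on the form domain $\mathfrak D$ of $H_s$.

Put $\delta O=\dot O+[O,B]$. Then $\partial_t(W^*OW)=W^*(\delta O)W$, and $\delta$ is a derivation that commutes with taking adjoints. Using $\dot\alpha_0=\beta(\dot\varphi)$ and $\dot\beta_x=-\dot\varphi(x)\alpha_0-\varphi(x)\beta(\dot\varphi)$, the commutation relations give
$$\delta\alpha_0=\alpha_0^*S_\sigma,\qquad\delta\beta_x=-\varphi(x)\beta(\dot\varphi)-\beta^*(\sigma_x)\alpha_0^2,\qquad\delta\nu=-(S_\sigma^*\alpha_0^2+\mathrm{h.c.}). \tag{5}$$

### 4.2 A calculus for error terms

Let $\mathfrak K$ be a Hilbert space. A $\mathfrak K$-valued *monomial* is an operator
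$$N^{-j/2}\,M\int A(x_1,\dots,x_p,y_1,\dots,y_{p'})\,\beta^*_{x_1}\cdots\beta_{x_p}^*\beta_{y_1}\cdots\beta_{y_{p'}} .$$
Here $j,p,p'\ge0$, the kernel $A$ is regular in $\mathfrak K\otimes L^2(\mathbb R^{3(p+p')})$, and $M$ is a word in $\alpha_0,\alpha_0^*,\nu$. If $M$ contains $l$ letters $\nu$, the *weight* of the monomial is $j+p+p'+2l$.

Let $\mathcal P_r(\mathfrak K)$ consist of the finite sums of monomials of weight at least $r$, where the number and shapes of the monomials are independent of $N$. Write $\mathcal P_r=\mathcal P_r(\mathbb C)$.

**Lemma 4.**

(a) If $P\in\mathcal P_r(\mathfrak K)$, then $\|P\Psi\|^2\le C\langle((\mathcal N+1)/N)^r\rangle$. If $P\in\mathcal P_2$, then $N|\langle P\rangle|\le C\langle\mathcal N+1\rangle$.

(b) $\mathcal P_r(\mathfrak K)\,\mathcal P_{r'}\subset\mathcal P_{r+r'}(\mathfrak K)$ and $\delta\mathcal P_r(\mathfrak K)\subset\mathcal P_r(\mathfrak K)$.

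*Proof.* (a) By the usual bounds for creation and annihilation operators, a monomial of weight at least $r$ maps $\{\mathcal N=n\}$ to $\mathfrak K\otimes\{\mathcal N=n+p-p'\}$ with norm at most $C((n+1)/N)^{r/2}$. Sum over $n$.

(b) Normal-order the product. Each contraction removes two fields and produces a factor $N^{-1}$, so the weight is preserved. It pairs variables of two different $L^2$ kernels, so the new kernel is regular in $L^2$ by Cauchy–Schwarz.

For $\delta$, use the Leibniz rule and (5). No substitution lowers the weight. The only new contractions pair $A$ with $\sigma$, which is regular in $L^2(\mathbb R^6)$. ∎

### 4.3 Completing the square

**Lemma 5.** If $\tau=1$, then $G-\mathcal K\in N\mathcal P_2$.

*Proof.* Let $\Theta_x=\beta^*(k_x)$ and $A(x,y)=v_N(x-y)\varphi(x)\varphi(y)$. Substituting $\alpha_x=\varphi(x)\alpha_0+\beta_x$ gives
$$\int\alpha^*h\alpha-\int c^*hc=\langle\varphi,h\varphi\rangle\alpha_0^*\alpha_0+\big[\beta^*(h\varphi)\alpha_0-S^*_{h_xk}\alpha_0^2+\mathrm{h.c.}\big]-\alpha_0^{*2}\alpha_0^2\int\Theta^*h\Theta, \tag{6}$$
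and
$$\begin{aligned}\tfrac12\iint V_N(\alpha_x^*\alpha_y^*\alpha_x\alpha_y-d_{xy}^*d_{xy})={}&\big[\beta^*((v_N*|\varphi|^2)\varphi)\,\alpha_0^*\alpha_0^2+\tfrac12S_A^*\alpha_0^2+\mathrm{h.c.}\big]\\&+\tfrac12\alpha_0^{*2}\alpha_0^2\iint v_N\Big(1+\frac\omega N\Big)|\varphi(x)\varphi(y)|^2 .\end{aligned}\tag{7}$$
The sum of the left sides is $N^{-1}(H-\mathcal K)$.

*Pair terms.* The scattering equation gives
$$h_xk=\tfrac12A-2\nabla\omega(x-y)\cdot\nabla\varphi(x)\varphi(y)+\omega(x-y)(h\varphi)(x)\varphi(y). \tag{8}$$
Only the symmetric part of this kernel contributes to $S^*_{h_xk}$. That part is $\frac12A+r$, where
$$r=-\nabla\omega(x-y)\cdot\big(\nabla\varphi(x)\varphi(y)-\varphi(x)\nabla\varphi(y)\big)+\tfrac12\omega(x-y)\,(h\varphi\otimes\varphi+\varphi\otimes h\varphi).$$
The first bracket vanishes on the diagonal. Hence $|\partial_t^jr|\le C_j|x-y|^{-1}\langle x\rangle^{-4}\langle y\rangle^{-4}$, and $r$ is regular in $L^2$. The pair terms in (6) and (7) therefore add up to $-(S_r^*\alpha_0^2+\mathrm{h.c.})\in\mathcal P_2$.

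*The last term of (6).* Normal ordering gives
$$\int\Theta^*h\Theta=N^{-1}\big(\langle k,h_xk\rangle-\|h^{1/2}K\bar\varphi\|^2\big)+\iint(K^*hK)(y,y')\,\beta_{y'}^*\beta_y .$$
By (8) and the Schur test, $hK$ is regular in $\mathcal B(L^2)$. Since $K$ is regular in Hilbert–Schmidt norm, so is $K^*hK$. Moreover $\langle k,h_xk\rangle=\frac12\langle k,A\rangle+\langle k,r\rangle$. Thus
$$\int\Theta^*h\Theta=\frac1{2N}\iint v_N\,\omega\,|\varphi(x)\varphi(y)|^2\quad\text{modulo }\mathcal P_2 .$$
This cancels the term containing $\omega/N$ in (7).

*Remaining terms.* Since $v_N$ has range $O(1/N)$, the function $N(v_N*|\varphi|^2-8\pi\mathfrak a|\varphi|^2)$ is regular in $L^\infty$. Also $\alpha_0^*\alpha_0=1-\nu$ and $\alpha_0^{*2}\alpha_0^2=(1-\nu)(1-\nu-N^{-1})$. Modulo $\mathcal P_2$, what remains is $\mathcal E(\varphi)+N^{-1}\Lambda(\mathcal E'(\varphi))$. ∎

### 4.4 The main estimate

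**Lemma 6.** For every $j\ge1$,
$$N\|(\delta^jc)\Psi\|_{\mathcal Q}^2+N\|(\delta^jd)\Psi\|_{\mathcal V}^2\le C_j\langle\Psi,(\mathcal N+1)\Psi\rangle .$$
The subscripts indicate the norm used in the variables $x$ and $(x,y)$, respectively.

*Proof.* **The field $c$.** Let $\Theta^{(j)}_x=\beta^*(\partial_t^jk_x)$. Normal ordering and (K) give
$$\|\Theta^{(j)}\Xi\|_{\mathcal Q}^2\le\big(N^{-1}\|\partial_t^jk\|^2_{\mathcal Q\otimes L^2}+C\|\partial_t^jK\|^2_{L^2\to\mathcal Q}\big)\|\Xi\|^2\le C_j\|\Xi\|^2 . \tag{9}$$
By (5), $\delta\beta$ and $\delta\beta^*$ lie in $\mathcal P_1(L^2)$. Hence, by (K),
$$\delta\Theta^{(j)}-\Theta^{(j+1)}=(\partial_t^jK)\,\delta\beta^*\in\mathcal P_1(\mathcal Q).$$
By Lemma 4(b), the class of finite sums
$$\mathcal M=\mathcal P_1(\mathcal Q)+\sum_j\Theta^{(j)}\mathcal P_1$$
is therefore invariant under $\delta$. By (9) and Lemma 4(a), each of its elements satisfies the required bound.

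It remains to show that $\delta c\in\mathcal M$. From (5),
$$\delta c_x=-\varphi(x)\beta(\dot\varphi)+\beta^*(\dot k_x-\sigma_x)\alpha_0^2+(K\delta\beta^*)_x\alpha_0^2+\Theta^{(0)}_x\,\delta(\alpha_0^2).$$
In the second term the singular parts cancel, leaving $\beta^*(\dot k_x-\sigma_x)=\varphi(x)\beta^*(\dot K\bar\varphi)$. So the first three terms lie in $\mathcal P_1(\mathcal Q)$. The fourth lies in $\mathcal M$ because $\delta(\alpha_0^2)\in\mathcal P_2$.

**The field $d$.** First consider a product $J_x\beta_y$, where $J_x\in\mathcal P_0$ with bounds uniform in $x$. By Lemma 4, each $\delta^iJ_x$ is bounded uniformly in $x$. Thus for all $i,i'\ge0$,
$$\iint V_N(x-y)\|(\delta^iJ_x)(\delta^{i'}\beta_y)\Psi\|^2\le C\|V\|_1\int\|(\delta^{i'}\beta_y)\Psi\|^2dy\le\frac CN\langle\mathcal N+1\rangle .$$
So $J_x\beta_y$, $J_y\beta_x$ and all their $\delta$-derivatives satisfy the required bound. By (K) and (5), this applies to $J_x=\varphi(x)\alpha_0$ and to $J_x=\delta\beta_x$.

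Now write $d_{xy}=d^0_{xy}+\varphi(x)\alpha_0\beta_y+\varphi(y)\alpha_0\beta_x$, where $d^0_{xy}=\beta_x\beta_y+N^{-1}k\,\alpha_0^2$. Since $[\beta_x,\delta\beta_y]=-N^{-1}\sigma(x,y)\alpha_0^2$,
$$\delta d^0_{xy}=(\delta\beta_x)\beta_y+(\delta\beta_y)\beta_x+N^{-1}(\dot k-\sigma)\alpha_0^2+N^{-1}k\,\delta(\alpha_0^2).$$
The first two terms have just been treated. In the third the singular parts cancel again: $\dot k-\sigma$ is a sum of tensor products of $\varphi\in L^\infty$ with regular $L^2$ functions, so it is regular in $\mathcal V$. The kernel $N^{-1}k$ is also regular in $\mathcal V$. Hence the last two terms lie in $\mathcal P_2(\mathcal V)$, and Lemma 4 bounds all their derivatives. ∎

**Corollary 7.** For all $j\ge0$ we have $\pm\delta^j\mathcal K\le C_j\mathcal Z$ and $\pm\delta^j\mathcal N\le C_j\mathcal Z$. If $\tau=1$, then
$$\pm(G-\mathcal K)\le C(\mathcal N+1),\qquad\pm\delta^jG\le C_j\mathcal Z,\qquad\lambda_0(G)\le C. \tag{10}$$

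*Proof.* For $\mathcal K$, use the Leibniz rule, Lemma 6, the bound $\pm\partial_t^jh\le C_jh$, and Cauchy–Schwarz. For $\mathcal N=N\nu$ and $G-\mathcal K$, use Lemmas 4 and 5.

For the last bound, keep $(s,\varphi)$ fixed and take $\tau=t\in[0,1]$. At $t=0$ the state $\varphi^{\otimes N}$ has $\langle\mathcal Z\rangle=1$. Since $\delta\mathcal Z\le C\mathcal Z$, Grönwall's lemma shows that $W(1)\varphi^{\otimes N}$ has $\langle\mathcal Z\rangle\le C$ at $t=1$. Hence $\langle G\rangle\le C$ in this state. ∎

From now on $\tau=1$.

## 5. Coercivity and gap for moving condensates

**Proposition 8.** Let $\mathfrak B\subset Y$ be bounded. There are $N_0$ and $\varepsilon_0>0$ with the following property. Let $N\ge N_0$, $0\le\varepsilon\le\varepsilon_0$, $s\in[0,1]$ and $\xi\in\mathfrak B$, and let $\varphi$ be a normalized multiple of $\psi_s+\varepsilon\xi$. Then
$$c\mathcal Z-C\le G\le C\mathcal Z,\qquad|\lambda_0(G)|\le C,\qquad\lambda_1(G)-\lambda_0(G)\ge c .$$

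*Proof.* By compactness it suffices to treat $s$ near a fixed $s_0$. Join $(s_0,\psi_{s_0})$ to $(s,\psi_s)$ through minimizers. Then continue through the normalized multiples of $\psi_s+t\xi$, $0\le t\le\varepsilon$, with phases chosen so that $\langle\varphi,\dot\varphi\rangle=0$. This is a concatenation of two paths with uniform bounds, of total length $\ell=|s-s_0|+\varepsilon$.

Take $\kappa\le1/2$ from (S1) at $s_0$. For normalized $\Phi\in\mathfrak D$ and $t\le\kappa/M$, let
$$y(t)=\big\langle W(t)\Phi,\ \big(G_t-(2\kappa-Mt)\mathcal N_t\big)W(t)\Phi\big\rangle .$$
By (10), $\langle\mathcal Z\rangle\le y+C\langle\mathcal N+1\rangle$. Corollary 7 then gives
$$\dot y\ge-C_1\langle\mathcal Z\rangle+M\langle\mathcal N\rangle\ge-C_1y-C_2\langle\mathcal N+1\rangle+M\langle\mathcal N\rangle,$$
with $C_1,C_2$ independent of $M$. Choose $M=C_2$, so that $\dot y\ge-C_1y-C_2$. By (S1), $y(0)\ge-C$, and therefore $y(t)\ge-C$.

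If $\ell\le\kappa/M$, this shows that $G_t\ge\kappa\mathcal N_t-C$ along the whole path. Together with (10) we obtain $c\mathcal Z_t\le G_t+C_3\le C\mathcal Z_t$ for some constant $C_3$.

Consequently $\pm\delta G\le C(G+C_3)$. By Grönwall's lemma and the min–max principle,
$$e^{-Ct}\le\frac{\lambda_i(G_t)+C_3}{\lambda_i(G_0)+C_3}\le e^{Ct},\qquad i=0,1 .$$
At $t=0$ the gap is bounded below by (S2), and $\lambda_0(G_0)\le C$. So the gap persists if $\ell$ is small, independently of $N$. ∎

## 6. An abstract adiabatic lemma

Fix a Hilbert norm $\|\cdot\|_+\ge\|\cdot\|$ on $\mathfrak D$. Call a symmetric form $A$ on $\mathfrak D$ *gapped* if
$$c\|\Phi\|_+^2-C\|\Phi\|^2\le\langle\Phi,A\Phi\rangle\le C\|\Phi\|_+^2,\qquad\lambda_0(A)\le C,\qquad\lambda_1(A)-\lambda_0(A)\ge c.$$
Its ground state $\Omega$ then satisfies $\|\Omega\|_+\le C$, and
$$X_A(\Phi):=\langle\Phi,(A-\lambda_0(A))\Phi\rangle\asymp\|\Phi-\langle\Omega,\Phi\rangle\Omega\|_+^2. \tag{11}$$
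Part (b) below is the usual superadiabatic expansion [ASY, Ne], carried out in the form norm. Its constants depend only on those in the hypotheses.

**Lemma 9.** Let $\|\Phi\|=1$.

(a) If $A$ and $A'$ are gapped and $\|A-A'\|_{\mathfrak D\to\mathfrak D^*}\le\eta$, then $X_{A'}(\Phi)\le C(X_A(\Phi)+\eta^2)$.

(b) Let $A(s)$ be gapped and regular in $\mathcal B(\mathfrak D,\mathfrak D^*)$, and let $i\varepsilon\dot\Phi=A\Phi$ with $\varepsilon\le1$. Then
$$X_{A(s)}(\Phi(s))\le C\big(X_{A(0)}(\Phi(0))+\varepsilon^2\big).$$
If $\dot A$ vanishes to infinite order at $0$ and $1$, then at $s=1$ one may replace $\varepsilon^2$ by $C_n\varepsilon^{2n}$, for any $n$.

*Proof.* (a) The lowest eigenvalues differ by $O(\eta)$, so we may assume both are zero. Let $\Omega^\perp$ be the component of $\Omega$ orthogonal to the ground state of $A'$. Then
$$X_{A'}(\Omega)=\langle\Omega^\perp,(A'-A)\Omega\rangle\le C\eta\,X_{A'}(\Omega)^{1/2}.$$
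So $X_{A'}(\Omega)\le C\eta^2$. Decompose $\Phi$ along $\Omega$ and use (11).

(b) On a fixed small circle around $\lambda_0$, the resolvent is uniformly bounded from $\mathfrak D^*$ to $\mathfrak D$. By the Riesz formulas, $\lambda_0$ is regular, and so are the ground state projection and the reduced resolvent $R$ in $\mathcal B(\mathfrak D^*,\mathfrak D)$. Subtract $\lambda_0$ from $A$, and choose $\Omega$ regular in $\mathfrak D$ with $\langle\Omega,\dot\Omega\rangle=0$. Since $|\frac d{ds}\langle A+1\rangle|\le C\langle A+1\rangle$, the propagator is bounded on $\mathfrak D$ uniformly in $\varepsilon$.

Define $\Phi_0=\Omega$ and
$$\Phi_{j+1}=iR\dot\Phi_j+b_{j+1}\Omega,\qquad\dot b_{j+1}=-\langle\Omega,\partial_s(iR\dot\Phi_j)\rangle,\qquad b_{j+1}(0)=0 .$$
These vectors are regular in $\mathfrak D$, and they satisfy $\langle\Omega,\dot\Phi_j\rangle=0$ and $A\Phi_{j+1}=i\dot\Phi_j$. Hence $\Phi^{[n]}=\sum_{j\le n}\varepsilon^j\Phi_j$ obeys
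$$(i\varepsilon\partial_s-A)\Phi^{[n]}=i\varepsilon^{n+1}\dot\Phi_n .$$
By Duhamel's formula, the solution starting at $\Phi^{[n]}(0)$ stays within $C_n\varepsilon^n$ of $\Phi^{[n]}$ in $\mathfrak D$.

Taking $n=1$ proves the first claim for $\Phi(0)=\Omega(0)$. In the flat case each $\dot\Phi_j$ vanishes to infinite order at the endpoints. Then $\Phi^{[n]}(0)=\Omega(0)$ and $\Phi^{[n]}(1)\in\mathbb C\Omega(1)$, which proves the second claim for this initial state. For general $\Phi(0)$, use linearity, (11) and the bound on the propagator. ∎

## 7. Proof of Theorem 1

Proposition 8 with $\varphi=\psi_s$ gives, for $N\ge N_0$, a gap for $H_s$ that is uniform in $s$ and $N$. It also gives
$$\langle\mathcal Z_s\rangle_{\Psi(s)}\asymp X(s)+1\qquad\text{whenever }\varphi_s\in\mathbb C\psi_s. \tag{12}$$
The gap yields $1-|\langle\Omega_s,\Psi(s)\rangle|^2\le CX(s)$, and (12) yields $ND(s)\le C(X(s)+1)$. It remains to bound $X$.

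Two ranges of parameters are elementary.

- For each of the finitely many $N<N_0$, the operator $H_s$ has compact resolvent and a simple ground state. Lemma 9(b) applied to $H_s$, together with $D\le1$, gives all the claims.
- For $\varepsilon>\varepsilon_0$, the bound $\pm\dot H\le CH$ gives $X(s)\le C(X(0)+N)$, which suffices.

So let $N\ge N_0$ and $\varepsilon\le\varepsilon_0$. Take a slow path with defect $\varrho$, and let $W$ be its frame. Set
$$\Phi(s)=\exp\Big(\frac{iN}\varepsilon\int_0^s\mathcal E_{s'}(\varphi_{s'})\,ds'\Big)W(s)^*\Psi(s).$$
We have $iB=\Lambda(i\dot\varphi)+NP$ with $P\in\mathcal P_2$. By (4), $i\varepsilon\dot\Phi=A\Phi$, where
$$A=W^*\big(H-N\mathcal E(\varphi)-i\varepsilon B\big)W=\widetilde G+W^*\big(\Lambda(\rho)-\varepsilon NP\big)W,\qquad\widetilde G=W^*GW. \tag{13}$$

Let $\|\Phi\|_+^2=\langle\Phi,\mathcal Z_0\Phi\rangle$. Since $\pm\delta\mathcal Z\le C\mathcal Z$, this is uniformly equivalent to $\langle W(s)\Phi,\mathcal Z_sW(s)\Phi\rangle$. By Corollary 7 and Proposition 8, $\widetilde G$ is gapped and regular. Since $\Lambda(\rho)\in\varrho N\mathcal P_1$, Lemma 4 gives, for all $j\ge0$,
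$$|\langle\Phi,\partial_s^j(A-\widetilde G)\Phi\rangle|\le C_j\big(\varepsilon\|\Phi\|_+^2+\sqrt N\varrho\,\|\Phi\|_+\|\Phi\|\big). \tag{14}$$

We draw two conclusions, decreasing $\varepsilon_0$ if necessary.

First, for large $C$ the quantity $\mathcal F=\langle\Phi,A\Phi\rangle+C(1+N\varrho^2)$ is comparable to $\|\Phi\|_+^2+N\varrho^2$. Moreover $\dot{\mathcal F}=\langle\Phi,\dot A\Phi\rangle\le C\mathcal F$. Hence, with no condition on $N\varrho^2$,
$$\langle\mathcal Z_s\rangle_{\Psi(s)}\le C\big(\langle\mathcal Z_0\rangle_{\Psi(0)}+N\varrho^2\big). \tag{15}$$

Second, by (14) and the min–max principle, there is $c_0>0$ such that $A$ itself is gapped and regular whenever $N\varrho^2\le c_0$.

**Part (a).** Take $\varphi=\psi$ and $\varrho=\varepsilon$. If $N\varepsilon^2>c_0$, then (12) and (15) give
$$X(s)\le C(X(0)+1+N\varepsilon^2)\le C'(X(0)+N\varepsilon^2).$$
If $N\varepsilon^2\le c_0$, note that $X(s)=X_{\widetilde G(s)}(\Phi(s))$. Apply Lemma 9(b) to $A$. At times $0$ and $s$, pass between $A$ and $\widetilde G$ by Lemma 9(a), with $\eta=C\sqrt N\varepsilon$. This gives the same bound.

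**Parts (b) and (c).** Take the path of Lemma 3 with $\varrho=\varepsilon^{n+1}$ for (b), and with $\varrho=e^{-c\varepsilon^{-1/\gamma}}$ for (c). At $s=0,1$ we have $\varphi_s\in\mathbb C\psi_s$, and $B$, $\dot\varphi$ and $\dot H$ vanish to infinite order. By (13), $\dot A$ also vanishes to infinite order there, and $X_{A(s)}(\Phi(s))=X(s)$ for $s=0,1$.

If $N\varrho^2>c_0$, then (12) and (15) give $X(1)\le C(X(0)+N\varrho^2)$. Otherwise Lemma 9(b) gives $X(1)\le C_n(X(0)+\varepsilon^{2n})$. Both claims follow. ∎

## 8. Proof of Theorem 2

**Part (a).** If $\dot\psi_s=0$, differentiating the GP equation gives $(\dot U_s-\dot\mu_s)\psi_s=0$. So $\chi_s\ne0$ when $\dot U_s$ is not constant.

By Theorem 1 we may assume that $N$ is large and $\varepsilon$ is small. Use the slow path $\varphi\propto\psi+i\varepsilon\chi$, which has defect $\varepsilon^2$. Since $\dot U_0=0$, we have $\chi_0=0$. Then (12) and (15) give
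$$\langle\mathcal Z_s\rangle_{\Psi(s)}\le C(1+N\varepsilon^4). \tag{16}$$

*Energy.* By (2), $\mathcal E_s(\varphi)=e_s+\varepsilon^2\langle\chi,L\chi\rangle+O(\varepsilon^4)$. Since $\|q\mathcal E'_s(\varphi)\|\le C\varepsilon$, the bound (16) gives
$$|\langle\Lambda(\mathcal E_s'(\varphi))\rangle|\le C(\varepsilon\sqrt N+N\varepsilon^3),\qquad|\langle G\rangle|\le C(1+N\varepsilon^4).$$
Insert these into (4) and use $E_s=Ne_s+O(1)$.

*Depletion.* Let $q^\psi=1-|\psi_s\rangle\langle\psi_s|$ and $\theta=\|q^\psi\varphi\|=\varepsilon\|\chi\|+O(\varepsilon^3)$. By (16), $\|q_1\Psi\|\le C(N^{-1/2}+\varepsilon^2)$, where the subscript refers to the first particle. Therefore
$$\sqrt D=\|q_1^\psi\Psi\|=\theta\,\|(1-q_1)\Psi\|+O(\|q_1\Psi\|)=\varepsilon\|\chi\|+O(N^{-1/2}+\varepsilon^2).$$

*Overlap.* Choose a self-adjoint one-body operator $J$ with $\|J\|\le1$ and $\langle\varphi,J\varphi\rangle-\langle\psi,J\psi\rangle=2\theta$. Decomposing $J$ into blocks along $\varphi$ gives
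$$\big\|\big(d\Gamma(J)-N\langle\varphi,J\varphi\rangle\big)\Psi\big\|\le C\sqrt N\langle\mathcal N+1\rangle^{1/2}\le C(\sqrt N+N\varepsilon^2).$$
In the same way, $\|(d\Gamma(J)-N\langle\psi,J\psi\rangle)\Omega_s\|\le C\sqrt N$. Evaluating $\langle\Omega_s,d\Gamma(J)\Psi\rangle$ in both ways yields
$$2N\theta\,|\langle\Omega_s,\Psi\rangle|\le C(\sqrt N+N\varepsilon^2),$$
which is the claim.

**Part (b).** The variable $Z=N^{-1/2}\sum_jx_j$ separates, with Hamiltonian $-\Delta_Z+|Z-(\sqrt Ny,0,0)|^2$. The relative Hamiltonian does not depend on $s$. So $\Psi(s)$ is the relative ground state times a coherent state.

The displacement $\zeta$ of this coherent state from the trap centre (position plus $i$ times momentum) solves $\dot\zeta=-2iT\zeta-\sqrt N\dot y$ with $\zeta(0)=0$. Hence
$$X(1)=|\zeta(1)|^2=N\Big|\int_0^1e^{2iTs}\dot y(s)\,ds\Big|^2,\qquad|\langle\Omega_1,\Psi(1)\rangle|^2=e^{-X(1)/2}.$$
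Suppose that $X(1)\le1$ for all large $N$ and all $T\ge K\log N$. Taking $N=\lfloor e^{T/K}\rfloor$ shows that the Fourier transform of $\dot y$, extended by zero, decays exponentially. Then $\dot y$ is analytic and compactly supported, so it vanishes. This contradicts the assumption that $y$ is nonconstant. ∎

## 9. Shallow wells

The method also covers non-confining wells at weak coupling, the regime considered in [GG], for smooth potentials and repulsive interactions.

**Theorem 10.** Assume (V), and (U) with $m=0$. Assume also that $\inf_s(\lambda_1(h_s)-\lambda_0(h_s))>0$. If $V$ is replaced by $gV$ with $g>0$ small enough, independently of $N$ and $T$, then Theorems 1 and 2(a) hold.

*Proof.* Confinement was used only for the construction of $\psi_s$ and $\mathcal L_s^{-1}$, for (S1) and (S2), and for the gap at fixed $N$.

At $g=0$ the map $\mathcal L_s$ is an isomorphism, because the reduced resolvent at an isolated eigenvalue preserves polynomial weights. For small $g$, the implicit function theorem gives $\psi_s=\psi_s^0+O(g)$, where $\psi_s^0$ is the ground state of $h_s$, and $\mathcal L_s$ remains invertible. By (2), $\psi_s$ is the minimizer.

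Fix $s$ and take $\varphi=\psi_s$. The function $\omega/g$ obeys the bounds in (1) up to constants independent of $g$, and $\int v_N\le Cg$. Every remainder in the proof of Lemma 5, except $-\langle\varphi,h\varphi\rangle\nu$, carries a factor $O(g)$. Hence
$$\pm\big(G-\mathcal K+\lambda_0(h)\mathcal N\big)\le Cg(\mathcal N+1).$$
Next, $h\ge\lambda_1(h)(1-|\psi^0\rangle\langle\psi^0|)$ and $N\|(c-\beta)\Psi\|_{L^2}^2\le Cg^2\langle\mathcal N+1\rangle$. These give $\mathcal K\ge\lambda_1(h)\mathcal N-Cg(\mathcal N+1)$. Therefore
$$G\ge(\lambda_1(h)-\lambda_0(h))\mathcal N-Cg(\mathcal N+1).$$
This is (S1). Since the kernel of $\mathcal N$ is one-dimensional, it also gives $\lambda_1(G)\ge\lambda_1(h)-\lambda_0(h)-Cg$.

Finally, repeat the trial state construction of Corollary 7 with $\tau=t/g$ for $0\le t\le g$. Property (K) holds uniformly in $g$, so the resulting state has $\langle\mathcal Z\rangle\le e^{Cg}$. Hence $\lambda_0(G)\le Cg$. For small $g$ this gives a uniform gap for all $N\ge2$. ∎
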